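\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Lifshitz tail on groups]{Lifshitz tail for Anderson models on finitely generated groups}
\author{Claude}
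\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrated density of states $\ell$ of the Anderson model on an arbitrary infinite Cayley graph, at distance $\lambda$ from the bottom of the spectrum. Let $v(\lambda)$ be the size of the smallest set which carries a free state of energy at most $\lambda$. We prove that $|\log\ell(\lambda)|$ is governed by $v$, with no loss of a constant factor in the energy. For every amenable group the prefactor is sharp as well: if the potential vanishes at a site with probability ${\rm e}^{-\nu}\in(0,1)$, then for every $\eps>0$ and small $\lambda$
$$(1-\eps)\,\nu\,v((1+\eps)\lambda)\le|\log\ell(\lambda)|\le(1+\eps)\,\nu\,v((1-\eps)\lambda).$$
For every non-elementary hyperbolic group we show that $\sqrt\lambda\,\log|\log\ell(\lambda)|$ has a finite positive limit, which we express by integrals over the boundary. As an application we find the exact logarithmic asymptotics of return probabilities of lamplighter walks over all amenable and all hyperbolic groups.
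\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Gamma$ be a group with a symmetric probability measure $\mu$, let $Pf(x)=\sum_y\mu(y)f(xy)$, and let $\rho$ be the norm of $P$ in $l^2(\Gamma)$. We consider the \emph{Anderson model}
\begin{equation}\label{eq:H}
H^\omega=(\rho-P)+V^\omega,\qquad V^\omega(x)=q_x(\omega),\quad x\in\Gamma,
\end{equation}
where the $q_x$ are i.i.d.\ nonnegative random variables on $(\Omega,\mathcal A,\Q)$ with distribution function $F_q$. The shift by $\rho$ places the bottom of the spectrum at zero. Our subject is the decay, as $\lambda\searrow0$, of the \emph{integrated density of states} (IDS)
$$\ell(\lambda)=\E\langle\delta_e,\mathbf 1_{[0,\lambda]}(H^\omega)\delta_e\rangle .$$

Lifshitz \cite{Lif} argued that a state of small energy needs a large region of nearly vanishing potential, so that $\ell(\lambda)$ should be the probability of the smallest such region. On $\Z^d$ this is a theorem. The exponent $d/2$ can be found in Simon \cite{Sim}, and exact constants follow from the work of Donsker and Varadhan \cite{DV} and of Biskup and K\"onig \cite{BK}. The proofs use boxes or tori, and a scaling limit.

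Much less is known on other groups. Antunovi\'c and Veseli\'c \cite{AV} computed exponents for percolation Hamiltonians on groups of polynomial growth and on certain lamplighter groups. Shou, Wang and Zhang \cite{SWZ} recently treated a class of graphs with Ahlfors regular growth. Work on wreath products by Pittet and Saloff-Coste \cite{PSC} and Erschler \cite{Er} gives estimates for the corresponding Laplace transforms on amenable groups, with non-matching constants in the exponent.

In the non-amenable case a set and its boundary have comparable sizes, and Dirichlet--Neumann bracketing is of no use. The results we are aware of concern radially symmetric spaces. Sznitman \cite{Szn1} studied the hyperbolic space. For regular trees, Bapst and Semerjian \cite{BS} predicted a double-exponential tail, and Hoecker-Escuti and Schumacher \cite{HS} proved that $\log\log|\log\ell(\lambda)|/\log\lambda\to-1/2$. In 2026 An and Pan \cite{AP} obtained the exact constant in the related lamplighter problem on trees. These methods do not reach other hyperbolic groups, such as the lattices of the hyperbolic plane, on which the Anderson model is now being investigated \cite{BO}.

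In this paper we prove Lifshitz's principle on every Cayley graph, and we find the exact double-exponential rate on every hyperbolic group. Our assumptions are the following.

\begin{itemize}
\item[\bf (G)] $\Gamma$ is infinite, and the support of the symmetric measure $\mu$ is finite and generates $\Gamma$.
\item[\bf (Q)] The $q_x$ are i.i.d.\ with values in $[0,\infty]$, $F_q(0)<1$, and $F_q(\kappa)>0$ for all $\kappa>0$.
\end{itemize}
The value $q_x=\infty$ means a Dirichlet condition at $x$. For $S\subset\Gamma$ let $\lambda_1(S)$ be the bottom of the spectrum of $\rho-P$ restricted to $l^2(S)$. Put
$$v(\lambda)=\min\{|S|:\lambda_1(S)\le\lambda\},\qquad g(\kappa)=\log\frac1{F_q(\kappa)}.$$
The nonrandom function $v$ is the inverse of the \emph{spectral profile} of $\Gamma$, measured from the bottom of the spectrum.

\begin{theorem}\label{th:main}
Assume {\bf (G)} and {\bf (Q)}. For every $\eps\in(0,1)$ there are $c,\delta>0$ such that for all sufficiently small $\lambda$
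\begin{equation}\label{eq:main}
c\,v((1+\eps)\lambda)\le|\log\ell(\lambda)|\le(1+\eps)\,v((1-\eps)\lambda)\,g(\delta\lambda).
\end{equation}
If $\Gamma$ is amenable, then also
\begin{equation}\label{eq:amen}
|\log\ell(\lambda)|\ge(1-\eps)\,v((1+\eps)\lambda)\,g(\lambda/\delta).
\end{equation}
\end{theorem}

\begin{remark}\textbf{(Interpretation)}
The number ${\rm e}^{-v(\lambda)g(\kappa)}$ is the probability that the potential stays below $\kappa$ on one optimal set. On amenable groups this single event accounts for the tail, up to factors $1\pm\eps$, whenever $g$ is slowly varying. This includes laws with an atom or with polynomial decay at zero. On non-amenable groups we do not identify the prefactor $c$. However, when $v$ grows exponentially, it is the precision $1\pm\eps$ inside $v$ which determines the leading term of $\log|\log\ell|$.
\end{remark}

\begin{theorem}\label{th:hyp}
Assume {\bf (G)} and {\bf (Q)}, and let $\Gamma$ be a non-elementary Gromov hyperbolic group. If $\log g(\kappa)=o(\kappa^{-1/2})$ as $\kappa\searrow0$, then
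$$\lim_{\lambda\searrow0}\sqrt\lambda\,\log|\log\ell(\lambda)|=\gamma .$$
The constant $\gamma\in(0,\infty)$ depends only on $(\Gamma,\mu)$ and is given by \eqref{eq:gamma}.
\end{theorem}

These results have consequences for random walks. For $k\ge2$, the \emph{switch--walk--switch} walk on the wreath product $\Z_k\wr\Gamma$ randomizes the lamp at its position, makes a $\mu$-step, and randomizes the lamp at the new position. Let $p_n$ be its return probability.

\begin{corollary}\label{cor:lamp}
Assume {\bf (G)}. If $\Gamma$ is amenable, then
$$\log p_{2n}\sim-\min_S\big(|S|\log k+2n\lambda_1(S)\big).$$
If $\Gamma$ is non-elementary hyperbolic, then
$$\log(\rho^{-2n}p_{2n})\sim-\frac{2\gamma^2}{\rho}\,\frac n{\log^2n}.$$
\end{corollary}

The first statement extends the Donsker--Varadhan theorem, for returning paths, to all amenable groups. The second extends \cite{AP} from trees to all hyperbolic groups.

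\begin{example}\label{ex}
Assume {\bf (Q)} and $\log g(\kappa)=o(\kappa^{-1/2})$. The limit of $\sqrt\lambda\log|\log\ell(\lambda)|$ is explicit in the following cases.
\begin{itemize}
\item[(1)] \textbf{Simple random walk on the $d$-regular tree, $d\ge3$:} it is $\pi d^{-1/2}(d-1)^{1/4}\log(d-1)$, in agreement with \cite{AP,BS}.
\item[(2)] \textbf{Switch--walk--switch on the amenable group $\Z_k\wr\Z$,} over the simple random walk: it is $\pi2^{-1/2}\log k$.
\end{itemize}
\end{example}

The factor $g$ in Theorem \ref{th:main}, and the binomial estimate which produces it in \eqref{eq:amen}, follow Kaleta and Pietruska-Pa{\l}uba \cite{KP}. For L\'evy operators in $\R^d$ they showed that the rate is, up to constants, a volume multiplied by $g$. Their argument, like ours, avoids bracketing. It has three steps:
\begin{itemize}
\item periodization reduces the IDS to a ground state in finite volume;
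\item truncation and Temple's inequality, following \cite{KS,Sim}, show that a low ground state forces most couplings to be small;
\item a binomial estimate bounds the probability of this event.
\end{itemize}
A general group has no finite quotients to periodize on, and we have no spectral gap to insert into Temple's inequality. We use a truncation and a binomial estimate twice. At a fixed scale they show that low energy states live on finite islands with few possible shapes. This gives Proposition \ref{prop:red}, our substitute for periodization, which is close in spirit to Sznitman's enlargement of obstacles \cite{Szn2}. At the scale of the islands we apply them again, with a level set of the ground state in place of the torus.

Theorem \ref{th:hyp} requires in addition a sharp Faber--Krahn inequality on hyperbolic groups (Theorem \ref{th:FK}). We deduce it from Gou\"ezel's estimates of the Green function \cite{Go}. The quotient of the Harish-Chandra function by the Green function serves as a harmonic coordinate, as in homogenization theory, and it replaces the radial symmetry of a tree.

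Section \ref{sec:prel} contains preliminaries. The two bounds on the IDS are proved in Sections \ref{sec:upper} and \ref{sec:lower}, and hyperbolic groups are treated in Section \ref{sec:hyp}. Corollary \ref{cor:lamp} and Example \ref{ex} are justified in Section \ref{sec:ex}.

\subsection*{Convention concerning constants}
The letters $c,C$ denote positive constants which may change from line to line. They may depend on $\Gamma,\mu,F_q$ and $\eps$, but never on $\lambda$ or $\omega$.

\section{Random walks and corresponding Schr\"odinger operators}\label{sec:prel}

\subsection{Quadratic forms}
We equip $\Gamma$ with the Cayley graph of $\supp\mu$. Its distance is $d$, $|x|=d(e,x)$, and $B_r=\{|x|\le r\}$. We write $p(x,x')=\mu(x^{-1}x')$. All functions are real. Let
$$\cE(f)=\langle f,(\rho-P)f\rangle,\qquad\cH(f)=\cE(f)+\sum_xq_xf(x)^2,$$
with $\infty\cdot0=0$. Let $\lambda_1^\omega(S)$ be the infimum of $\cH(f)$ over unit vectors supported in $S$. Clearly $\lambda_1^\omega(S)\ge\lambda_1(S)$.

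Under {\bf (G)} there is a function $h>0$ with $Ph=\rho h$. If $\Gamma$ is amenable, then $\rho=1$ and one can take $h=1$. See \cite[Sections 7 and 12]{Wo} for both facts. For any such $h$, the equation shows that $h(x')/h(x)$ is bounded over neighbors $x,x'$. Expanding the square gives
\begin{equation}\label{eq:gs}
\cE(f)=\frac12\sum_{x,x'}p(x,x')h(x)h(x')\Big(\frac{f(x)}{h(x)}-\frac{f(x')}{h(x')}\Big)^2 .
\end{equation}
Hence $\lambda_1(S)>0$ for finite $S$. There are finitely many connected sets of each size up to translation, so $v(\lambda)\to\infty$ as $\lambda\searrow0$. Also $v(\lambda)<\infty$, because $\rho$ is the top of the spectrum of $P$.

\subsection{The integrated density of states}
The operator $H^\omega$ is defined by the form $\cH$ on $l^2(\{q_x<\infty\})$. We extend $\Pi_\lambda=\mathbf 1_{[0,\lambda]}(H^\omega)$ by zero to $l^2(\Gamma)$. A random set or operator is \emph{covariant} if a left translation of $\omega$ translates it accordingly. In particular $\Pi_\lambda$ is covariant, and $\E\,\Pi_\lambda(x,x)=\ell(\lambda)$ for all $x$. We need the usual monotonicity of the von Neumann dimension.

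\begin{lemma}\label{lem:trace}
Let $X$ be a covariant random subset of $\Gamma$. If almost surely no nonzero function in the range of $\Pi_\lambda$ vanishes on $X$, then $\ell(\lambda)\le\Q[e\in X]$.
\end{lemma}

\begin{proof}
The partial isometry $W$ in the polar decomposition of $\mathbf 1_X\Pi_\lambda$ is covariant. It satisfies $W^*W=\Pi_\lambda$ and $WW^*\le\mathbf 1_X$. Therefore
\[\ell(\lambda)=\E\sum_xW(x,e)^2=\E\sum_xW(e,x^{-1})^2=\E\,WW^*(e,e)\le\Q[e\in X].\qedhere\]
\end{proof}

\section{The upper bound for the IDS}\label{sec:upper}

\subsection{The reduction to finite sets}
In this section we prove \eqref{eq:amen} and the first inequality in \eqref{eq:main}. Both rest on the following estimate, in which the supremum is over nonrandom sets.

\begin{proposition}\label{prop:red}
Assume {\bf (G)} and {\bf (Q)}. For every $\eps\in(0,1)$ there are $C_0,\lambda_0>0$ such that for all $\lambda\le\lambda_0$ and $m>0$
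$$\ell(\lambda)\le C_0\,{\rm e}^{-m}+C_0\,{\rm e}^{\eps m}\sup_{|\Lambda|\le C_0m}\Q\big[\lambda_1^\omega(\Lambda)\le(1+\eps)\lambda\big].$$
\end{proposition}

Fix $\kappa_0>0$ with $p_0:=F_q(\kappa_0)<1$, and let $O=\{x:q_x>\kappa_0\}$. The truncated potential $\kappa_0\mathbf 1_O\le V^\omega$ controls every function near $O$.

\begin{lemma}\label{lem:local}
For every $j\ge0$ there is a nonrandom constant $C(j)$ such that
$$\sum_{d(x,O)\le j}f(x)^2\le C(j)\,\cH(f).$$
\end{lemma}

\begin{proof}
For $j=0$ take $C(0)=1/\kappa_0$. Let $t(x,x')$ be the summand in \eqref{eq:gs}. For neighbors $x,x'$ it is comparable to $(f(x)-f(x')h(x)/h(x'))^2$. So $f(x)^2\le C(f(x')^2+t(x,x'))$. The degree is bounded, and the claim follows by induction on $j$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red} -- the islands and the trace estimate}

\emph{Step 1. Nets.} Given an integer $r\ge1$, let $U=\{x:d(x,O)>r\}$. A \emph{net} is a finite set whose points are at mutual distances greater than $2r$, and which is connected by steps of length at most $4r+1$. It is \emph{vacant} if at least half of its points lie in $U$.

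Put $w=2\log|B_{4r+1}|\ge1$. Traversing a spanning tree, we see that a given vertex belongs to at most ${\rm e}^{wn}$ nets with $n$ points. The balls of radius $r$ around the points of a net are disjoint. So the number of its points in $U$ is binomial, and the net is vacant with probability at most $2^np_0^{n|B_r|/2}$. Since $|B_{4r+1}|\le|B_r|^5$ and $|B_r|\to\infty$, we can fix $r$ such that
$$2p_0^{|B_r|/2}\le{\rm e}^{-w-w/\eps}.$$
Then for every $x\in\Gamma$ and $n>0$
\begin{equation}\label{eq:net}
\Q[x\text{ belongs to a vacant net with at least $n$ points}]\le2{\rm e}^{-wn/\eps}.
\end{equation}
If $Y$ is a finite connected set, then every maximal subset of $Y$ with mutual distances greater than $2r$ is a net. It has at least $|Y|/|B_{2r}|$ points, and it can be chosen to contain a prescribed vertex of $Y$. We call it a net of $Y$.

\smallskip
\emph{Step 2. Islands.} Fix an integer $k$ with $\pi^2C(r+1)/(8k^2)\le\eps/2$, and put
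$$M=4k|B_{2r}|,\qquad R=kM+2r.$$
A \emph{clearing} is a connected component of $U$ with at least $M$ vertices. By \eqref{eq:net} all clearings are almost surely finite. Let $\tau(x)$ be the least number of vertices outside $U$ on a path from $x$ to a clearing. The \emph{islands} are the connected components of $\cD=\{\tau<k\}$.

We claim that almost surely every island lies in the $R$-neighborhood of a vacant net.

For $x\in\cD$ take a self-avoiding path which realizes $\tau(x)$ and stops on entering a clearing. This path stays in $\cD$. Before its last vertex it has at most $k-1$ vertices outside $U$, and at most $k$ stretches in $U$, each with fewer than $M$ vertices. So $x$ is within distance $kM$ of a clearing in the same island.

Call two clearings \emph{linked} if they are joined by a path with at most $2k$ vertices outside $U$. The clearings assigned to neighboring points of $\cD$ are equal or linked. Hence the clearings of an island form a connected graph under this relation.

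Take a tree of $n$ linked clearings, and let $Y$ be their union with the $n-1$ linking paths. Then $|Y|\ge nM$ and $|Y\setminus U|\le2kn$. A net of $Y$ has at least $4kn$ points, so it is vacant. By \eqref{eq:net}, an island therefore has finitely many clearings. Using all of them proves the claim.

\smallskip
\emph{Step 3. Localization.} Let $\theta=\frac\pi2\min(\tau/k,1)$. Along an edge $\theta$ changes by at most $\pi/(2k)$, and it does not change if both endpoints are in $U$. So it changes only within distance $r+1$ of $O$. The IMS localization formula and Lemma \ref{lem:local} give
\begin{align*}
\cH(f\cos\theta)+\cH(f\sin\theta)-\cH(f)&=\sum_{x,x'}p(x,x')f(x)f(x')\big(1-\cos(\theta(x)-\theta(x'))\big)\\
&\le\frac{\pi^2}{8k^2}\sum_{d(x,O)\le r+1}f(x)^2\le\frac\eps2\,\cH(f).
\end{align*}
If $d(x,O)>r+M$, then the ball of radius $M$ around $x$ lies in $U$. In that case $x$ is in a clearing and $\theta(x)=0$. Hence $\|f\sin\theta\|^2\le C(r+M)\cH(f)$.

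Now let $f$ be a unit vector in the range of $\Pi_\lambda$. The function $\tilde f=f\cos\theta$ is supported in $\cD$, and
$$\cH(\tilde f)\le(1+\eps/2)\lambda,\qquad\|\tilde f\|^2\ge1-C(r+M)\lambda .$$
For small $\lambda$ this gives $\cH(\tilde f)<(1+\eps)\lambda\|\tilde f\|^2$. Different islands are not adjacent, so both sides split into sums over islands. Thus $f$ is not identically zero on some island $\cK$ with $\lambda_1^\omega(\cK)\le(1+\eps)\lambda$. The union of such islands is covariant, and Lemma \ref{lem:trace} yields
$$\ell(\lambda)\le\Q\big[e\text{ lies in an island }\cK\text{ with }\lambda_1^\omega(\cK)\le(1+\eps)\lambda\big].$$

\smallskip
\emph{Step 4. Counting.} On this event $\cK$ lies in the $R$-neighborhood $\Lambda$ of a vacant net meeting $B_R$, and $\lambda_1^\omega(\Lambda)\le(1+\eps)\lambda$. By \eqref{eq:net}, nets with at least $\eps m/w$ points contribute at most $2|B_R|{\rm e}^{-m}$. There are at most $2|B_R|{\rm e}^{\eps m}$ smaller nets meeting $B_R$, and for each of them $|\Lambda|\le|B_R|m$. The proposition follows with $C_0=2|B_R|$.\qed

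\subsection{Level sets of the ground state}
On amenable groups a low ground state forces the couplings to be small on a large set with small boundary.

\begin{lemma}\label{lem:level}
Let $\Gamma$ be amenable and $\eps\in(0,1)$. There is $C_1$ with the following property. If $\Lambda$ is finite and $\lambda_1^\omega(\Lambda)\le\lambda$, then some $S\subset\Lambda$ satisfies
$$|S|\ge v((1+\eps)\lambda),\qquad\sum_{x\in S}q_x\le C_1\lambda|S|,\qquad|\partial S|\le C_1\sqrt\lambda\,|S|,$$
where $\partial S$ is the set of oriented edges leaving $S$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be a normalized ground state on $\Lambda$, and let $n=v((1+\eps)\lambda)$. The support of $f$ has at least $n$ points. Let $a>0$ be the $n$-th largest value of $f$, counted with multiplicity. Write $f=\psi+\phi$, where $\psi=(f-a)_+$ and $\phi=f\wedge a$. By \eqref{eq:gs} with $h=1$ we have $\cE(\psi)\le\lambda$ and $\cH(\phi)\le\lambda$.

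The support of $\psi$ has fewer than $n$ points, so $(1+\eps)\lambda\|\psi\|^2\le\cE(\psi)\le\lambda$. Therefore $\|\phi\|\ge c:=1-(1+\eps)^{-1/2}$. Each set $S_u=\{\phi^2\ge u\}$, $0<u\le a^2$, has at least $n$ points, and
$$\int_0^{a^2}|S_u|\,{\rm d}u=\|\phi\|^2\ge c^2,\qquad\int_0^{a^2}\sum_{x\in S_u}q_x\,{\rm d}u\le\lambda .$$
As in Cheeger's inequality,
$$\int_0^{a^2}|\partial S_u|\,{\rm d}u=\sum_{\text{edges }\{x,x'\}}|\phi(x)^2-\phi(x')^2|\le C\cE(\phi)^{1/2}\|\phi\|\le C\sqrt\lambda .$$
Hence $\lambda^{-1}\sum_{x\in S_u}q_x+\lambda^{-1/2}|\partial S_u|\le(1+C)c^{-2}|S_u|$ for some $u$.
\end{proof}

\subsection{Conclusion of the proof of the upper bound}
For a general group, apply Proposition \ref{prop:red} with $m=v((1+\eps)\lambda)/(2C_0)$. Every set with $|\Lambda|\le C_0m$ has $\lambda_1^\omega(\Lambda)\ge\lambda_1(\Lambda)>(1+\eps)\lambda$. So $\ell(\lambda)\le C_0{\rm e}^{-m}$. As $m\to\infty$, this gives the first inequality in \eqref{eq:main}.

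Now let $\Gamma$ be amenable and let $\eps$ be small. Put
$$\lambda'=(1+\eps)\lambda,\quad n=v((1+\eps)\lambda'),\quad\delta=\frac\eps{2C_1},\quad g_\lambda=g(\lambda/\delta),\quad m=ng_\lambda .$$
For small $\lambda$ we have $g_\lambda\ge g(\kappa_0)>0$. Let $|\Lambda|\le C_0m$. If $\lambda_1^\omega(\Lambda)\le\lambda'$, then Lemma \ref{lem:level} gives a set $S\subset\Lambda$ of some size $j\ge n$ with $|\partial S|\le C\sqrt\lambda\,j$. At most $\eps j$ of its sites have $q_x>\lambda/\delta$. For a fixed $S$, the probability of the last property is at most
$$\binom j{\lfloor\eps j\rfloor}{\rm e}^{-(1-\eps)jg_\lambda}\le\exp\big(\eps j\log({\rm e}/\eps)-(1-\eps)jg_\lambda\big).$$

A finite set $S$ is determined by $\partial S$, which is chosen among at most $C|\Lambda|\le Cjg_\lambda$ oriented edges. For $u\in(0,1)$, a set of $N$ elements has at most $u^{-i}(1+u)^N$ subsets of size at most $i$. Taking $u=\sqrt\lambda$, we see that the number of possible sets $S$ of size $j$ is at most
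$$\exp\big(C\sqrt\lambda\,|\log\lambda|\,j+C\sqrt\lambda\,jg_\lambda\big)\le{\rm e}^{\eps jg_\lambda}$$
for small $\lambda$. With $\eps'=2\eps+\eps\log({\rm e}/\eps)/g(\kappa_0)$ we obtain
$$\Q[\lambda_1^\omega(\Lambda)\le\lambda']\le\sum_{j\ge n}{\rm e}^{-(1-\eps')jg_\lambda}\le C{\rm e}^{-(1-\eps')m}.$$
Proposition \ref{prop:red} now gives $\ell(\lambda)\le C{\rm e}^{-(1-\eps-\eps')m}$. Since $m\to\infty$ as $\lambda\searrow0$, and $\eps'\to0$ as $\eps\to0$, this proves \eqref{eq:amen}.

\section{The lower bound for the IDS}\label{sec:lower}

One trial function suffices, and no bracketing is needed.

\begin{lemma}\label{lem:lower}
Let $\eps\in(0,1)$, $\lambda>0$ and $n=v((1-\eps)\lambda)$. Then
$$\ell(\lambda)\ge\frac\eps{2n}\,F_q(\eps\lambda/2)^n .$$
This holds for every law of $q$ on $[0,\infty]$, including $q\equiv0$.
\end{lemma}

\begin{proof}
Take a unit vector $f$ with $\cE(f)\le(1-\eps)\lambda$, supported in a set $S$ of size $n$. With probability $F_q(\eps\lambda/2)^n$ we have $q_x\le\eps\lambda/2$ on $S$. Then $\cH(f)\le(1-\eps/2)\lambda$, and Markov's inequality for the spectral measure of $f$ gives $\langle f,\Pi_\lambda f\rangle\ge\eps/2$. On the other hand, $\langle f,\Pi_\lambda f\rangle\le\sum_{x\in S}\Pi_\lambda(x,x)$ for every $\omega$. It remains to take expectations.
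\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:lower}, $|\log\ell(\lambda)|\le ng(\eps\lambda/2)+\log(2n/\eps)$. The last term is negligible, because $n\to\infty$ and $g(\eps\lambda/2)\ge g(\kappa_0)$ for small $\lambda$. This proves the second inequality in \eqref{eq:main}. The other inequalities were proved in Section \ref{sec:upper}. All of them remain true when $\delta$ is decreased, so one $\delta$ can be used throughout.
\end{proof}

\section{Hyperbolic groups and the asymptotics of the IDS}\label{sec:hyp}

In this section $\Gamma$ is non-elementary hyperbolic. Its boundary is $\partial\Gamma$, and $\overline\Gamma=\Gamma\cup\partial\Gamma$. The Gromov product based at $e$ is $(\cdot|\cdot)$.

\subsection{The Green function and the conformal measure}
Let
$$G(x,z)=\sum_{n\ge0}\rho^{-n}P^n(x,z),\qquad K(x,z)=\frac{G(x,z)}{G(e,z)}.$$
The kernel $G$ is symmetric and left invariant, and $PG=\rho(G-I)$. We use the following results of Gou\"ezel \cite[Theorem 1.1 and Section 2]{Go}, valid under {\bf (G)}.
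\begin{itemize}
\item[(a)] $P^{2n}(e,e)\asymp\rho^{2n}n^{-3/2}$.
\item[(b)] The sums $\sum_{|x|=j}G(e,x)^2$ are bounded uniformly in $j$.
\item[(c)] $G(x,z)\asymp G(x,w)G(w,z)$ if $w$ is within a given distance of a geodesic from $x$ to $z$.
\item[(d)] There are $C,\alpha>0$ such that, if $2n:=d(x,z)+d(x',z')-d(x,x')-d(z,z')\ge C$, then
$$\Big|\frac{G(x,z)G(x',z')}{G(x',z)G(x,z')}-1\Big|\le C{\rm e}^{-\alpha n}.$$
\end{itemize}
By (a), $G$ is finite, while $\sum_xG(e,x)^2=\sum_n(n+1)\rho^{-n}P^n(e,e)=\infty$. The loops at $e$ which visit $x$ have length at least $2|x|$ and total weight $G(e,x)^2/G(e,e)$. So $G(e,x)\to0$ as $|x|\to\infty$, and (c) improves this to
\begin{equation}\label{eq:decay}
G(e,x)\le C{\rm e}^{-c|x|}.
\end{equation}
By (d), $K(x,\cdot)$ extends to a positive continuous function on $\overline\Gamma$. It satisfies $K(xy,z)=K(x,z)K(y,x^{-1}z)$. For $\xi\in\partial\Gamma$, the function $h=K(\cdot,\xi)$ solves $Ph=\rho h$.

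A finite measure $\sigma$ on $\partial\Gamma$ is \emph{conformal} if
\begin{equation}\label{eq:conf}
\int\psi(y^{-1}\xi)K(y,\xi)^2\,\sigma({\rm d}\xi)=\int\psi\,{\rm d}\sigma
\end{equation}
for all continuous $\psi$ and all $y\in\Gamma$. It is enough to check this for $y\in\supp\mu$. The next lemma is the Patterson--Sullivan argument, cf.\ \cite{Co}.

\begin{lemma}\label{lem:conf}
There is exactly one conformal probability measure $\sigma$.
\end{lemma}

\begin{proof}
Normalize the measures $\sum_{|z|\le j}G(e,z)^2\delta_z$ and take a weak limit point in $\overline\Gamma$. The total masses diverge, so the limit lives on $\partial\Gamma$. It is conformal by (b) and the identity $K(y,z)G(e,z)=G(e,y^{-1}z)$.

Let $\sigma,\sigma'$ be conformal probabilities. Their supports are $\Gamma$-invariant, hence equal to $\partial\Gamma$. On the shadow $\mathcal O_x=\{\xi:(x|\xi)\ge|x|-r\}$ we have $K(x,\xi)\asymp1/G(e,x)$ by (c). Thus
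$$\sigma(\mathcal O_x)\asymp G(e,x)^2\,\sigma(x^{-1}\mathcal O_x),$$
and the same holds for $\sigma'$. For large $r$ the complements of the sets $x^{-1}\mathcal O_x$ have uniformly small diameter. So the last factor is bounded below, and $\sigma(\mathcal O_x)\asymp\sigma'(\mathcal O_x)$.

The shadows with $|x|=j$ cover $\partial\Gamma$ with bounded multiplicity, and their diameters tend to zero as $j\to\infty$. It follows that $\sigma\ge c\sigma'$ for some $c>0$. Take the largest such $c$. If $c<1$, the same argument applied to $(\sigma-c\sigma')/(1-c)$ and $\sigma'$ contradicts maximality. Hence $\sigma=\sigma'$.
\end{proof}

\subsection{The harmonic coordinate and the constant $\gamma$}
For $x,z\in\Gamma$ and $y\in\supp\mu$ put
$$\Xi(x,z)=\int K(x,\eta)K(z,\eta)\,\sigma({\rm d}\eta),\quad T(x,z)=\frac{\Xi(x,z)}{G(x,z)},\quad\beta(y,z)=T(y,z)-T(e,z).$$
By \eqref{eq:conf}, $\Xi$ is left invariant. Hence $T(xy,z)-T(x,z)=\beta(y,x^{-1}z)$. Since $P\Xi(\cdot,z)=\rho\,\Xi(\cdot,z)$ and $\Xi(e,e)=1$, we obtain
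\begin{equation}\label{eq:div}
\beta(y^{-1},y^{-1}z)=-\beta(y,z),\qquad\sum_y\mu(y)K(y,z)\beta(y,z)=\frac{\rho\,\mathbf 1_{\{z=e\}}}{G(e,e)^2}.
\end{equation}

\begin{lemma}
Each function $\beta(y,\cdot)$ extends continuously to $\overline\Gamma$. In particular, $\beta$ is bounded and \eqref{eq:div} holds for all $z\in\overline\Gamma$.
\end{lemma}

\begin{proof}
With $\Theta(z,\eta)=K(z,\eta)/G(e,z)$ we have
$$\beta(y,z)=\int\Theta(z,\eta)\Big(\frac{K(y,\eta)}{K(y,z)}-1\Big)\sigma({\rm d}\eta).$$
Consider the set of $\eta$ with $j\le(z|\eta)<j+1$. There the bracket is $O({\rm e}^{-\alpha j})$ by (d). Let $w$ be the point at distance $j\wedge|z|$ from $e$ on a fixed geodesic from $e$ to $z$. It is within bounded distance of all three sides of the triangle $e,z,\eta$. So (c) gives
$$\Theta(z,\eta)\asymp K(w,\eta)/G(e,w)\asymp K(w,\eta)^2 .$$
The last function has integral $1$ by \eqref{eq:conf}. Hence the set $\{(z|\eta)\ge j\}$ contributes $O({\rm e}^{-\alpha j})$ to the integral, absolutely and uniformly in $z$. On its complement the integrand is bounded by a constant depending only on $j$.

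Let $z\to\xi\in\partial\Gamma$. The set $\{(\xi|\eta)\ge j\}$ eventually contributes $O({\rm e}^{-\alpha j})$, and the integrand stays bounded outside this set. It remains to show that the integrand converges for each $\eta\ne\xi$. Apply (d) with $x\to\eta$ and $x'=e$. In this case $n=(z|z')-(x|z)$, so $\Theta(z,\eta)/\Theta(z',\eta)\to1$ as $z,z'\to\xi$. Thus $\beta(y,z)$ has a limit at every boundary point, which proves the lemma.
\end{proof}

Let $b(y,z)=-2\log K(y,z)$, and define
\begin{equation}\label{eq:gamma}
A=\frac12\sum_y\mu(y)\int K\beta^2\,{\rm d}\sigma,\qquad B=\frac12\sum_y\mu(y)\int K\beta\,b\,{\rm d}\sigma,\qquad\gamma=\frac{\pi B}{\sqrt A},
\end{equation}
where $K,\beta,b$ are evaluated at $(y,\xi)$.

\subsection{Asymptotics of the spectral profile and of the IDS}

\begin{theorem}\label{th:FK}
We have $A,B>0$ and $\lim_{\lambda\searrow0}\sqrt\lambda\,\log v(\lambda)=\gamma$.
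\end{theorem}

\begin{proof}
\emph{Step 1. The mass of the Green function.} Let $u(x)=G(x,e)$. For large $L$ put
$$a(x)=\frac1L\big(-2\log u(x),\,T(x,e)\big)\in\R^2,\qquad\mathsf M_L=\frac1L\sum_xu(x)^2\,\delta_{(a(x),\,x^{-1})}.$$
For $y\in\supp\mu$ we have
\begin{equation}\label{eq:incr}
u(xy)=K(y,x^{-1})u(x),\qquad a(xy)-a(x)=\frac1L\big(b(y,x^{-1}),\beta(y,x^{-1})\big).
\end{equation}
By (b) and \eqref{eq:decay}, the measures $\mathsf M_L$ are uniformly bounded on compact subsets of $\R^2\times\overline\Gamma$. Let $\mathsf M$ be a vague limit point as $L\to\infty$. Since $|T(x,e)|\le C(1+|x|)$, it is carried by $\mathcal C\times\partial\Gamma$, where $\mathcal C=\{|a_2|\le Ca_1\}$ is a cone.

By \eqref{eq:incr} and the substitution $x\mapsto xy$, the projection of $\phi(a)\mathsf M$ to $\partial\Gamma$ is conformal for every nonnegative $\phi\in C_c(\R^2)$. Lemma \ref{lem:conf} gives $\mathsf M=\mathsf m\otimes\sigma$ for some measure $\mathsf m$ on $\mathcal C$.

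For $\psi\in C_c^\infty(\R^2)$, summation by parts and \eqref{eq:div} give
$$\frac12\sum_{x,y}\mu(y)u(x)u(xy)\beta(y,x^{-1})\big(\psi(a(xy))-\psi(a(x))\big)=-\rho\,\psi(a(e)).$$
We expand the difference using \eqref{eq:incr} and pass to the limit:
\begin{equation}\label{eq:transport}
\int(B\,\partial_1\psi+A\,\partial_2\psi)\,{\rm d}\mathsf m=-\rho\,\psi(0).
\end{equation}
This extends to every smooth $\psi$ whose support meets $\mathcal C$ in a compact set. Choosing a nonincreasing function of $a_1$ with $\psi(0)=1$, we see that $B>0$. Then $A>0$ by the Cauchy--Schwarz inequality. Next, for $\phi\in C_c^\infty(\R^2)$ choose $\psi(a)=-\int_0^\infty\phi(a+t(B,A))\,{\rm d}t$. This gives
\begin{equation}\label{eq:ray}
\int\phi\,{\rm d}\mathsf m=\rho\int_0^\infty\phi(tB,tA)\,{\rm d}t .
\end{equation}
So the limit point is unique, and $\mathsf m$ is uniform on a ray.

\smallskip
\emph{Step 2. The upper bound for $v$.} Take $\phi,\vartheta\in C_c^\infty(0,1)$ with $\phi\ne0$ and $\vartheta=1$ near $\supp\phi$. Put
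$$\psi(a)=\vartheta(a_1)\phi(Ba_2/A),\qquad f(x)=u(x)\psi(a(x)).$$
For large $L$ we have $f(e)=0$. Since $Pu=\rho u$ away from $e$, the computation behind \eqref{eq:gs} gives
$$\cE(f)=\frac12\sum_{x,y}\mu(y)u(x)u(xy)\big(\psi(a(xy))-\psi(a(x))\big)^2 .$$
On the ray we have $\psi=\phi(a_1)$, $\partial_1\psi=0$ and $\partial_2\psi=(B/A)\phi'(a_1)$. So \eqref{eq:incr} and \eqref{eq:ray} yield
$$\lim_{L\to\infty}L^2\,\frac{\cE(f)}{\|f\|^2}=\frac{B^2}A\,\frac{\int_0^1\phi'^2}{\int_0^1\phi^2}.$$
The infimum of the right side over $\phi$ is $\gamma^2$. The support of $f$ lies in $\{u^2\ge{\rm e}^{-L}\}$, and this set has at most $CL{\rm e}^L$ points by (b) and \eqref{eq:decay}. Hence $\limsup\sqrt\lambda\log v(\lambda)\le\gamma$.

\smallskip
\emph{Step 3. The lower bound for $v$.} Let $\gamma'>0$, and suppose that $v(L^{-2})\le{\rm e}^{\gamma'L}$ along a sequence $L\to\infty$. We must show that $\gamma'\ge\gamma$. Take unit vectors $f\ge0$ with $\cE(f)\le L^{-2}$ and $|\supp f|\le{\rm e}^{\gamma'L}$. Fix $\xi\in\partial\Gamma$ and $h=K(\cdot,\xi)$. This time put
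$$a(x)=-\frac2L\log f(x),\qquad\mathsf N_L=\sum_{f(x)>0}f(x)^2\,\delta_{(a(x),\,x^{-1}\xi)} .$$
We have $a\ge0$, and the set $\{a>\gamma'+s\}$ has mass at most ${\rm e}^{-sL}$. So a subsequence of $\mathsf N_L$ converges weakly to a probability measure $\mathsf N$ on $[0,\gamma']\times\partial\Gamma$.

Below, $K,b,\beta$ are evaluated at $(y,x^{-1}\xi)$, so that $K=h(xy)/h(x)$. Let $D=f(xy)-Kf(x)$. Formula \eqref{eq:gs} becomes
\begin{equation}\label{eq:D}
\frac12\sum_{x,y}\mu(y)\frac{D^2}K=\cE(f)\le L^{-2}.
\end{equation}
For $\phi\in C_c^\infty(\R)$ let $\Phi(t)=t^2\phi(-2L^{-1}\log t)$, with $\Phi(0)=0$. Its second derivative is bounded uniformly in $L\ge1$. Taylor's formula at the point $Kf(x)$ gives
\begin{equation}\label{eq:taylor}
\frac{\Phi(f(xy))}{K^2}-\Phi(f(x))=\frac bL f(x)^2\phi'(a(x))+\frac{2D}Kf(x)\phi(a(x))+O\Big(\frac{f(x)^2}{L^2}+D^2\Big).
\end{equation}
Terms containing $f(x)$ are read as zero when $f(x)=0$.

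By \eqref{eq:D}, the absolute values of \eqref{eq:taylor} sum to $O(1/L)$. Multiply \eqref{eq:taylor} by $K^2\psi((xy)^{-1}\xi)$, where $\psi\in C(\partial\Gamma)$, and sum over $x$. In the limit we find that, for $\phi\ge0$, the projection of $\phi(a)\mathsf N$ to $\partial\Gamma$ is conformal. By Lemma \ref{lem:conf}, $\mathsf N=\mathsf n\otimes\sigma$ for a probability measure $\mathsf n$ on $[0,\gamma']$.

By \eqref{eq:div}, the flow $\mu(y)h(x)h(xy)\beta$ from $x$ to $xy$ is antisymmetric and has no divergence. Its pairing with the gradient of the finitely supported function $\Phi(f)/h^2$ therefore vanishes:
$$\sum_{x,y}\mu(y)K\beta\,\Big(\frac{\Phi(f(xy))}{K^2}-\Phi(f(x))\Big)=0.$$
Insert \eqref{eq:taylor}, multiply by $L/2$, and use the Cauchy--Schwarz inequality with \eqref{eq:D}. We get
$$\Big|\frac12\sum_{x,y}\mu(y)K\beta b\,f(x)^2\phi'(a(x))\Big|\le2\Big(\frac12\sum_{x,y}\mu(y)K\beta^2f(x)^2\phi(a(x))^2\Big)^{1/2}+O(1/L).$$
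In the limit this reads
$$B\,\Big|\int\phi'\,{\rm d}\mathsf n\Big|\le2\sqrt A\,\Big(\int\phi^2\,{\rm d}\mathsf n\Big)^{1/2}\le\sqrt A\int(1+\phi^2)\,{\rm d}\mathsf n .$$
For $0<s<\pi/\gamma'$ choose $\phi$ equal to $\tan(s(a-\gamma'/2))$ on $[0,\gamma']$. There $\phi'=s(1+\phi^2)$, so $Bs\le\sqrt A$. Letting $s\to\pi/\gamma'$ gives $\gamma'\ge\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hyp}]
Take logarithms in \eqref{eq:main} and multiply by $\sqrt\lambda$. By Theorem \ref{th:FK} and the assumption on $g$, all limit points lie between $\gamma/\sqrt{1+\eps}$ and $\gamma/\sqrt{1-\eps}$. Now let $\eps\to0$.
\end{proof}

\section{Discussion and examples}\label{sec:ex}

\subsection{Return probabilities of lamplighter walks}
We prove Corollary \ref{cor:lamp}. Let $q_x=0$ with probability $1/k$, and $q_x=\infty$ otherwise. Then $g\equiv\log k$. Given a closed path of the lamplighter which visits $j$ sites, all lamps end in their initial state with probability $k^{-j}$. This gives the known identity (see \cite{LNW})
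\begin{equation}\label{eq:moments}
p_n=\int(\rho-\lambda)^n\,\ell({\rm d}\lambda),\qquad n\ge1 .
\end{equation}
Let $\mathcal L(t)=\int{\rm e}^{-t\lambda}\ell({\rm d}\lambda)$. The odd moments in \eqref{eq:moments} are nonnegative. Hence for $0<\lambda<\rho$
\begin{equation}\label{eq:sandwich}
(1-\lambda/\rho)^{2n}\ell(\lambda)\le\rho^{-2n}p_{2n}\le2\int(1-s/\rho)_+^{2n-1}\ell({\rm d}s)\le2\mathcal L\Big(\frac{2n-1}\rho\Big).
\end{equation}

Suppose that $\Gamma$ is amenable, and put
$$\chi(t)=\min_S\big(|S|\log k+t\lambda_1(S)\big)=\min_{\lambda>0}\big(v(\lambda)\log k+t\lambda\big).$$
This function is concave, tends to infinity, and is $o(t)$. In particular a minimizer $\lambda_t$ tends to zero. Using \eqref{eq:main} and \eqref{eq:sandwich} at $\lambda=\lambda_{2n}/(1-\eps)$, we get $\log p_{2n}\ge-(1+O(\eps))\chi(2n)$. Conversely, if \eqref{eq:amen} holds for $\lambda\le\lambda_0$, then
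$$\mathcal L(t)=t\int_0^\infty{\rm e}^{-t\lambda}\ell(\lambda)\,{\rm d}\lambda\le{\rm e}^{-t\lambda_0}+{\rm e}^{-\frac{1-\eps}{1+\eps}\chi(t)}\,t\int_0^\infty{\rm e}^{-\eps t\lambda}\,{\rm d}\lambda .$$
This gives the matching upper bound.

Suppose that $\Gamma$ is non-elementary hyperbolic, and put $\lambda_\pm=(1\pm\eps)\gamma^2/\log^2n$. By Theorem \ref{th:hyp} there is $c>0$ such that $|\log\ell(\lambda_+)|\le n^{1-c}$ and $|\log\ell(\lambda_-)|\ge n^{1+c}$ for large $n$. Use $\lambda_+$ on the left of \eqref{eq:sandwich}, and the bound $\mathcal L(t)\le\ell(\lambda_-)+{\rm e}^{-t\lambda_-}$ on the right. This completes the proof of the corollary.

\subsection{Regular trees}
Consider simple random walk on the $d$-regular tree, the Cayley graph of a free product of $d$ copies of $\Z_2$. Here $K(y,\xi)=(d-1)^{1/2}$ for the neighbor $y$ in the direction of $\xi$, and $K(y,\xi)=(d-1)^{-1/2}$ for the other neighbors. By symmetry $\beta$ takes one value in the first case and one in the second. By \eqref{eq:div} these values are opposite. So $\beta$ is proportional to $b$, and
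$$\frac{B^2}A=\frac12\sum_y\mu(y)Kb^2=\frac{\sqrt{d-1}}d\,\log^2(d-1).$$
This is Example \ref{ex}(1). Since $\rho=2\sqrt{d-1}/d$, Corollary \ref{cor:lamp} returns the constant $\pi^2\log^2(d-1)$ of \cite{AP}.

\subsection{Wreath products over amenable groups}
Theorem \ref{th:main} can also be used to compute spectral profiles. Let $\Gamma$ be amenable, and let $\tilde v$ be the function $v$ of the switch--walk--switch walk on $\Z_k\wr\Gamma$. For every $\eps\in(0,1)$ and small $\lambda$,
\begin{equation}\label{eq:wreath}
(1-\eps)\,v((1+\eps)\lambda)\log k\le\log\tilde v(\lambda)\le v(\lambda)\log k+\log v(\lambda).
\end{equation}

For the upper bound, take an optimal set $S\subset\Gamma$. Lift its ground state to the $|S|k^{|S|}$ elements whose position and lit lamps lie in $S$. The lift has the same Rayleigh quotient.

For the lower bound, note that by \eqref{eq:moments} the IDS of the free operator on $\Z_k\wr\Gamma$ coincides on $[0,1)$ with the function $\ell$ appearing there. Lemma \ref{lem:lower}, applied on $\Z_k\wr\Gamma$ with $q\equiv0$, gives $\tilde v((1-\eps)\lambda)\ge\eps/(2\ell(\lambda))$. Now apply \eqref{eq:amen} and adjust $\eps$.

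Inequality \eqref{eq:wreath} is a spectral counterpart, with exact constants, of the isoperimetric estimates in \cite{Er}, and it can be iterated. For simple random walk on $\Z$ we have $v(\lambda)\sim\pi/\sqrt{2\lambda}$. Hence $\log\tilde v(\lambda)\sim\pi\log k/\sqrt{2\lambda}$, and \eqref{eq:main}, applied on $\Z_k\wr\Z$, gives Example \ref{ex}(2).

\begin{thebibliography}{99}

\bibitem{AP} C. An, M. Pan: \emph{Return probability for the switch--walk--switch lamplighter walk on a regular tree}, preprint 2026, arXiv:2605.21744.

\bibitem{AV} T. Antunovi\'c, I. Veseli\'c: \emph{Equality of Lifshitz and van Hove exponents on amenable Cayley graphs}, J. Math. Pures Appl. 92 (2009).

\bibitem{BS} V. Bapst, G. Semerjian: \emph{Lifshitz tails on the Bethe lattice: a combinatorial approach}, J. Stat. Phys. 145 (2011).

\bibitem{BO} S. Becker, I. Oltman: \emph{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, preprint 2026, arXiv:2609.20798.

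\bibitem{BK} M. Biskup, W. K\"onig: \emph{Long-time tails in the parabolic Anderson model with bounded potential}, Ann. Probab. 29 (2001).

\bibitem{Co} M. Coornaert: \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem{DV} M.D. Donsker, S.R.S. Varadhan: \emph{On the number of distinct sites visited by a random walk}, Comm. Pure Appl. Math. 32 (1979).

\bibitem{Er} A. Erschler: \emph{Isoperimetry for wreath products of Markov chains and multiplicity of selfintersections of random walks}, Probab. Theory Related Fields 136 (2006).

\bibitem{Go} S. Gou\"ezel: \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).

\bibitem{HS} F. Hoecker-Escuti, C. Schumacher: \emph{The Anderson model on the Bethe lattice: Lifshitz tails}, preprint 2014.

\bibitem{KP} K. Kaleta, K. Pietruska-Pa{\l}uba: \emph{Lifshitz tail for continuous Anderson models driven by L\'evy operators}, preprint 2019.

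\bibitem{KS} W. Kirsch, B. Simon: \emph{Lifshitz tails for periodic plus random potentials}, J. Stat. Phys. 42 (1986).

\bibitem{LNW} F. Lehner, M. Neuhauser, W. Woess: \emph{On the spectrum of lamplighter groups and percolation clusters}, Math. Ann. 342 (2008).

\bibitem{Lif} I.M. Lifshitz: \emph{Energy spectrum structure and quantum states of disordered condensed systems}, Soviet Physics Uspekhi 7 (1965).

\bibitem{PSC} C. Pittet, L. Saloff-Coste: \emph{On random walks on wreath products}, Ann. Probab. 30 (2002).

\bibitem{SWZ} L. Shou, W. Wang, S. Zhang: \emph{Edge localization and Lifshitz tails for graphs with Ahlfors regular volume growth}, preprint 2026, arXiv:2604.01584.

\bibitem{Sim} B. Simon: \emph{Lifshitz tails for the Anderson model}, J. Stat. Phys. 38 (1985).

\bibitem{Szn1} A.S. Sznitman: \emph{Lifschitz tail and Wiener sausage on hyperbolic space}, Comm. Pure Appl. Math. 42 (1989).

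\bibitem{Szn2} A.S. Sznitman: \emph{Brownian Motion, Obstacles and Random Media}, Springer, 1998.

\bibitem{Wo} W. Woess: \emph{Random Walks on Infinite Graphs and Groups}, Cambridge University Press, 2000.

\end{thebibliography}
\end{document}
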